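\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\rk}{\operatorname{rk}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\begin{document}
\title[The Elementary Theory of a Free Group]
{Cancellation-Free Images and the Complexity of the Elementary Theory of a Free Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The elementary theory of a nonabelian free group is shown to be primitive
recursive. A sentence with $k$ blocks of quantifiers is decided in time bounded
by a tower of exponentials of height linear in $k$. The main step is to show
that the truth value of any formula at any tuple of reduced words is certified
by a bounded number of pairs of equal subwords.
\end{abstract}
\maketitle

\section{Introduction}\label{se:intro}

The purpose of this paper is to bound the time needed to decide whether a
first-order sentence is true in a free group.

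G.~Makanin \cite{Mak} showed that the existential theory is decidable.
A.~Ko\'scielski and L.~Pacholski \cite{KP} found that his scheme is not
primitive recursive, and V.~Diekert, C.~Guti\'errez and C.~Hagenah \cite{DGH}
later placed the existential theory in polynomial space. O.~Kharlampovich and
A.~Myasnikov \cite{KM} proved that the full theory is decidable, answering a
question of Tarski. We know of no published primitive recursive bound for the
full theory. We give one here, and we obtain an elementary bound for each fixed
number of quantifier alternations.

Our starting point is the work of L.~Comerford and C.~Edmunds \cite{CE} on the
equations
\[
[x_1,y_1]\dots[x_g,y_g]=U\qquad\text{and}\qquad x_1^2\dots x_g^2=U .
\]
They show that the solutions of minimal genus come from writing $U$ as a
cancellation-free image of a Wicks form. Solvability is thus explained by
boundedly many pairs of equal or inverse subwords of $U$. We prove that every
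first-order property has an explanation of this kind.

The results are stated in \S\ref{se:bands}. The combinatorial tools are
developed in \S\ref{se:frames}, the theorem on subwords is proved in
\S\ref{se:cert}, and the algorithm is given in \S\ref{se:alg}. We work in a
free group of infinite rank. From the solution of Tarski's problems we use only
the theorem of Z.~Sela \cite{Sela} and of Kharlampovich and Myasnikov
\cite{KM} that a nonabelian free factor of a free group is an elementary
subgroup, and we use it only to pass to finite rank.

\section{Bands and Certificates}\label{se:bands}

Put $\exp_0(n)=n$ and $\exp_{k+1}(n)=2^{\exp_k(n)}$. A bound is
{\em elementary} if it is at most $\exp_k$ for some fixed $k$. All constants in
$O(\cdot)$ are absolute.

Let $H$ be the free group on $a_1,a_2,\dots$, and let $F(A)$ denote the free
group on a set $A$. If $q$ is a tuple in a free group $K$ of at most countable
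rank, we say that a formula {\em holds at} $q$ if it is true of $q$ in
$K*H\cong H$. We shall often use the following consequence of this definition.
\begin{equation}\label{eq:factor}
\text{Embedding $K$ as a free factor of another such group preserves truth
at $q$.}
\end{equation}

A {\em list} is a finite tuple of reduced words. A {\em position} is an
occurrence of a letter in it. A {\em gap} is a place between consecutive
positions or at an end of an entry. An interval of positions is considered to
contain its two end gaps.

A {\em band} is a pair of nonempty intervals, its {\em bases}, that spell equal
or mutually inverse words. It matches the positions and gaps of one base with
those of the other. A set $X$ of bands thus generates equivalence relations on
positions and on gaps. We write $X\le Y$ if $X$-equivalent positions are always
$Y$-equivalent. The {\em lift} $q^X$ of the list $q$ is obtained by giving each
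class of positions a generator of its own. It is again a list, and $q$ is a
cancellation-free image of it.

We call $X$ a {\em certificate} for a formula $\phi$ at $q$ if, for every set
of bands $E\ge X$ on $q$, the formula $\phi$ holds at $q^E$ exactly when it
holds at $q$. We say that $\phi$ {\em has certificates of size} $t$ if it has a
certificate with at most $t$ bands at every list. Formulas here have no
constants.

These are our results.

\begin{theorem}\label{th:main}
There are a constant $C$ and an algorithm with the following property. Given a
prenex sentence of length $n$ with $k\ge1$ blocks of like quantifiers, possibly
with basis elements as constants, the algorithm decides in time $\exp_{Ck}(n)$
whether the sentence is true in a nonabelian free group. In particular, the
elementary theory of a nonabelian free group is primitive recursive.
\end{theorem}

\begin{theorem}\label{th:cert}
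There is an elementary function $f$ with the following property. Let $p$ and
$x$ be tuples of at most $t$ variables each. If $\phi(p,x)$ has certificates of
size $t$, then $\exists x\,\phi(p,x)$ has certificates of size $f(t)$.
\end{theorem}

A quantifier-free formula of length $n$ has certificates of size $n^2$. Indeed,
an inequation $W(q)\ne1$ persists in every lift. For an equation $W(q)=1$, draw
the factors of $W(q)$ as consecutive geodesics in the Cayley tree, and take a
band for the intersection of each pair of them. A formula and its negation have
the same certificates. So Theorem \ref{th:cert} gives certificates of size
$\exp_{O(k)}(n)$ for formulas with $k$ blocks of quantifiers.

If some position of a word lies in no base of a certificate, the corresponding
lift is primitive. Thus Theorem \ref{th:cert} extends, with explicit bounds,
the statement that a definable subset or its complement is negligible. That
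statement was conjectured by M.~Bestvina and M.~Feighn and proved in
\cite{KM2} by means of quantifier elimination.

We need a little more terminology. The {\em cuts} of $X$ are the end gaps of
its bases and of the entries of the list. A gap is {\em marked} if it is
equivalent to a cut. A {\em block} is an interval between consecutive marked
gaps. Bands carry blocks to blocks.

Part (b) of the next lemma is a form of Makanin's transformation of
generalized equations; compare also \cite{AHT}.

\begin{lemma}\label{le:basic}
Let $X$ be a set of bands on a list with $m$ entries.
\begin{itemize}
\item[(a)] An interval containing a marked gap can be carried by a succession
of bands to an interval containing a cut. There are at most $8(|X|+m)$ classes
of blocks. Distinct positions of one block are inequivalent.
\item[(b)] Delete some entries, and some prefixes and suffixes of the others.
The relation induced on the remaining positions is generated by at most $|X|$
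bands.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Follow a chain of bands from the gap to a cut. If at some stage the
interval is not inside the next base, it contains an end of that base. In
particular each class of blocks has a member adjacent to a cut. The last
assertion holds because no nonempty reduced word is its own inverse.

(b) By symmetry it is enough to delete the last position $\pi$ of an entry.
Discard the identity bands. No remaining band has $\pi$ in both bases. Among
the bands with a base containing $\pi$, let $\beta$ be a longest. Use $\beta$
to move each other base containing $\pi$ into the second base of $\beta$. This
does not change the relation. Now only $\beta$ involves $\pi$, and we shorten
$\beta$ by one letter.
\end{proof}

If $Y$ is a set of bands on a list $(q,x)$, we write $Y|q$ for a set of bands
on $q$ supplied by (b).

Write the entries of $q$ on a wedge of circles and identify $X$-equivalent
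edges. This gives a based graph $\Gamma(X)$ labeled by the letters of $q$. We
denote the rank of its fundamental group by $\rk X$.

A {\em fold} identifies two edges with the same origin and the same label. It
is surjective on fundamental groups \cite{Sta}. Two paths with the same label
can be identified by identifying their origins and then folding. Hence adding
a band raises the rank by at most one, and lengthening a band does not raise
it.

\section{Frames}\label{se:frames}

Throughout this section $q$ is a fixed list with $m$ entries.

A gap is {\em singular} for $X$ if its vertex in $\Gamma(X)$ is the base vertex
or has three outgoing edges with distinct labels. It is then singular for every
$X'\ge X$. It is also marked, since an unmarked gap gives a vertex of degree
two other than the base vertex.

We call $X$ a {\em frame} if all its cuts are singular. We then choose one
block from each class and call the chosen blocks the {\em petals} of $X$. The
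petals divide $\Gamma(X)$ into arcs whose ends, apart from the base vertex,
have degree at least three. So a frame has at most $3\rk X$ petals.

A band is {\em $N$-admissible} for a set of bands $X$ if, for some $L$, its
length is at least $L/N$ and its bases meet only blocks of $X$ of length at
most $L$. A frame has {\em cost at most $N$} if it is reached from the empty
frame by at most $N$ steps, each of which adds an $N$-admissible band and
produces a frame.

We show first that all frames of bounded cost lie below a single small set of
bands. We then show that such frames capture the essential part of any small
set of bands. These two lemmas play the role of the finiteness theorems of Sela
\cite{Sela3} and of Bestvina and Feighn \cite{BF}. Treating the longest pieces
first, with a separate argument for periodic ones, is an idea used by
L.~Bulteau and C.~Komusiewicz \cite{BK} for string partitions.

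\begin{lemma}\label{le:envelope}
For each $N$ there is a set of bands $\widehat X_N$, of size bounded by an
elementary function of $N$ and $m$, such that $X\le\widehat X_N$ for every
frame $X$ of cost at most $N$.
\end{lemma}

\begin{proof}
Let $S$ be a set of bands and put $n=|S|+m$. We shall find $S^+\supseteq S$ of
size $O(n^3N^2)$ whose relation contains every band that is $N$-admissible for
$S$. This suffices. If $X\le S$ is a frame, its marked gaps are singular and so
are marked for $S$. A band admissible for $X$ is therefore admissible for $S$.
We may thus obtain $\widehat X_N$ by applying $S\mapsto S^+$ to the empty set
$N$ times.

In the definition of admissibility we may take $L$ to be the length of a block,
which leaves $O(n)$ values. Fix one and put $\ell=\lceil L/N\rceil$. An
admissible band is a union of bands of length $\ell$. Apply Lemma
\ref{le:basic}(a) to the union of a base of such a band and a block meeting it.
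This carries the base to within distance $2L$ of a cut. So it is enough to
generate all bands of length $\ell$ whose bases are that close to cuts.

Divide these intervals into $O(nN)$ families, so that the left ends of the
members of one family differ by less than $\ell/8$. We claim that five bands
generate all the bands of a given orientation from one family to another. We
may assume the orientation is preserved.

The members of the first family have a common subinterval $J$ longer than
$7\ell/8$. Bands with the same shift unite to form a single band. Suppose that
more than one shift occurs. The difference of two shifts is less than $\ell/4$
and is a period of the word on $J$. By the theorem of Fine and Wilf it is a
multiple of the least period $d$.

Let $R$ and $R'$ be the maximal intervals of period $d$ containing $J$ and its
images, respectively. Take the two bands that translate $R$ and $R'$ by $d$,
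and one of the given bands. These three generate all the given bands whose
first base is inside $R$. A band whose first base passes an end of $R$ must
match that end with the corresponding end of $R'$, and this determines its
shift. So two more bands suffice.
\end{proof}

Let $X$ be a frame, $Y$ a set of bands, and $e_1,\dots,e_r$ the petals of $X$
in some order. A position of $e_i$ is {\em private} if it is
$(X\cup Y)$-equivalent to no other position of $e_i,\dots,e_r$. We say that $X$
{\em separates} $Y$ if the order can be chosen so that
$|e_1|\ge\dots\ge|e_r|$ and at least half of the positions of each petal are
private. In that case $X$ also separates every $Y'\le Y$.

\begin{lemma}\label{le:separate}
Let $X$ be a frame of cost at most $M$, let $|Y|\le b$, and suppose that
$\rk(X\cup Y)\le\rho$. Then $X$ is contained in a frame that separates $Y$, has
at most $3\rho$ petals, and has cost at most $M+4(3\rho+1)5^{3\rho}b$.
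\end{lemma}

\begin{proof}
We enlarge $X$ step by step and retire its petals one at a time. Let $\Lambda$
be the union of the blocks whose classes have not been retired. We maintain a
set $B$ of bands with bases in $\Lambda$ such that
\begin{equation}\label{eq:inv}
\text{on $\Lambda$, the relation of $X\cup Y$ is generated by $X$-equivalence
and $B$.}
\end{equation}
At first $\Lambda$ is everything and $B=Y$. While $\Lambda$ is nonempty, let
$L$ be the greatest length of a block in $\Lambda$, and proceed as follows.

{\em Case 1: some band of $B$ has length at least $L/(4|B|)$.} Remove it from
$B$. Unless it is an identity band, lengthen it at both ends as far as possible
within $\Lambda$, and add the result to $X$. The new band is
$4|B|$-admissible, \eqref{eq:inv} still holds, and $\rk(X\cup Y)$ does not
increase.

At each end, the lengthening stops either because a base has reached a marked
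gap or because the next two letters differ. In both cases the new cuts are
singular, so $X$ is still a frame. The retired blocks are unaffected.

{\em Case 2: there is no such band.} Retire a petal $e$ of length $L$, and let
$\Lambda'$ be what remains of $\Lambda$. The bases of $B$ have total length
less than $L/2$. So at least half of the positions of $e$ are $X$-equivalent to
no position in a base of $B$. By \eqref{eq:inv}, the $(X\cup Y)$-class of such
a position meets $e$ only once and misses $\Lambda'$. All later bands lie in
$\Lambda'$, so the position is private at the end.

Each base of $B$ meets the blocks equivalent to $e$ only in an initial and a
terminal segment. Cut each band into at most five, so that every base lies
either in $\Lambda'$ or in one such block. Use $X$ to move the bases of the
second kind into $e$. Then delete $e$ by Lemma \ref{le:basic}(b), regarding $e$
and the components of $\Lambda'$ as separate entries. This restores
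\eqref{eq:inv} on $\Lambda'$ with at most $5|B|$ bands.

The process ends, since Case 1 decreases $|B|$ and Case 2 decreases $\Lambda$.
The final frame $X$ separates $Y$. The private positions show that the images
of the petals in $\Gamma(X\cup Y)$ are linearly independent $1$-chains. Hence
$\rk X\le\rk(X\cup Y)\le\rho$, and Case 2 occurred at most $3\rho$ times. It
follows that $|B|\le5^{3\rho}b$ throughout, and that Case 1 occurred at most
$(3\rho+1)5^{3\rho}b$ times.
\end{proof}

Private positions allow a change of basis, much as in the argument of
Yu.~Merzlyakov \cite{Mer}. Suppose that $X$ separates $Y$. Let $\tilde e_i$ be
the word on the petal $e_i$ in $q^{X\cup Y}$, and let $A$ be an alphabet
containing the generators of this lift. Choose a private position in each
$e_i$. Call its letter $z_i$, inverting a generator if necessary so that
$z_i\in A$. Put $A^0=A-\{z_1,\dots,z_r\}$.

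\begin{lemma}\label{le:basis}
The set $\{\tilde e_1,\dots,\tilde e_r\}\cup A^0$ is a basis of $F(A)$. Give
$\tilde e_i$ weight $|e_i|$ and the letters of $A^0$ weight one. If $z_j^{\pm1}$
occurs at most $c|e_i|/|e_j|$ times in $\tilde e_i$ whenever $i<j$, then each
$z_i$ is a word of weight at most $2(c+2)^r|e_i|$ in this basis.
\end{lemma}

\begin{proof}
We have $\tilde e_i=u_iz_iv_i$, where $u_i$ and $v_i$ involve none of
$z_1,\dots,z_i$. So $z_r,\dots,z_1$ may be exchanged in turn for
$\tilde e_r,\dots,\tilde e_1$. If $z_i$ has weight $\lambda_i|e_i|$, then
$\lambda_i\le2+c\sum_{j>i}\lambda_j$, and the bound follows.
\end{proof}

\section{Certificates for a Quantified Formula}\label{se:cert}

The difficulty in Theorem \ref{th:cert} is to pass from a witness for a lift of
$q$ to a witness for $q$ itself. We shall express the witness in the basis of
Lemma \ref{le:basis} and substitute the original petals. The substitution
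causes cancellation, and we must show that few bands account for it.

Fix a list $q$, a number $N$, and a set of bands $E\ge\widehat X_N$. Put
$q'=q^E$. Every frame on $q$ of cost at most $N$ is then also a set of bands on
$q'$. Let $x'$ be another list and $Y$ a set of at most $t$ bands on $(q',x')$.
Assume that $q$ and $x'$ have at most $t$ entries each.

Let $X$ be a frame on $q$ of cost at most $M\le N$ that separates $Y|q$, with
petals $e_1,\dots,e_r$. Put
\[
y=(\tilde q,\tilde x)=(q',x')^{X\cup Y},
\]
written in a new alphabet $A$. Once the letters $z_i$ are chosen, Lemma
\ref{le:basis} lets us define
\[
\theta:F(A)\to H*F(A),\qquad \theta(\tilde e_i)=e_i,\qquad
\theta(a)=a\quad(a\in A^0).
\]

Let $R$ be a wedge of $r$ circles spelling $e_1,\dots,e_r$ and of one loop for
each letter of $A$. The words of $q$ are read along the circles, and those of
$y$ along the loops. An element $w\in F(A)$, written in the basis of Lemma
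\ref{le:basis}, gives a closed path in $R$ whose label represents $\theta w$.

A {\em folding} is a graph $\Delta$ obtained from $R$ by any sequence of folds.
Let $w_\Delta$ be the reduced closed path in $\Delta$ determined by $w$. We
call $w$ {\em $n$-tame} if there is a folding $\Delta$ such that
\begin{itemize}
\item[(i)] $w_\Delta$ spells the reduced word $\theta w$, and
\item[(ii)] on the list $(q,y,\theta w)$, the relation of lying on the same
edge of $\Delta$ is generated by at most $n$ bands.
\end{itemize}

Several foldings can be combined by making all their folds. Property (i)
persists. The combined relation is generated by the union of the sets of bands,
because every edge of $R$ carries a position of $(q,y)$.

In particular, the product of an $n$-tame element and an $n'$-tame element is
$(n+n'+3)$-tame. To see this, combine the foldings and fold along the cancelled
subwords, which takes one band. Tie the reduced product to its factors with two
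more bands, and delete the factors by Lemma \ref{le:basic}(b).

\begin{lemma}\label{le:tame}
There is a polynomial $D=D(r,t)$ such that, if $N\ge(M+2)^D$, the letters $z_i$
can be chosen so that every subword of $y$ is $(M+2)^D$-tame.
\end{lemma}

We deduce the theorem before proving the lemma.

\begin{proof}[Proof of Theorem \ref{th:cert}]
Suppose first that $\phi(q,x)$ holds for some $x$, and let $Y$ be a certificate
at $(q,x)$. If $E\ge Y|q$, then $\phi$ holds at $(q,x)^{E\cup Y}$, whose first
part is $q^E$. So $Y|q$ is a certificate for $\exists x\,\phi$.

Now suppose that $\exists x\,\phi$ fails at $q$. We claim that $\widehat X_N$
is a certificate, for a suitable $N=\exp_2(O(t^2))$. Otherwise there are
$E\ge\widehat X_N$ and $x'$ such that $\phi$ holds at $(q',x')$, where
$q'=q^E$. Let $Y$ be a certificate of size at most $t$ at $(q',x')$.

{\em A sequence of frames.} We construct frames
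$X_0\subseteq X_1\subseteq\dots\subseteq X_{2t+2}$ on $q$. Let $r_n$ be the
number of petals of $X_n$, and $M_n$ a bound on its cost. The frame $X_0$ is
empty, and Lemma \ref{le:separate} gives a frame $X_1$ separating $Y|q$.

Given $X_n$ with $n\ge1$, apply Lemma \ref{le:tame}. Write $A_n$ and
$(\tilde q_n,\tilde x_n)$ for the alphabet and the lift that occur there, and
put $x_n=\theta\tilde x_n$. Combine the foldings for the entries of
$\tilde x_n$ into one folding $\Delta_n$. Let $Z_n$ consist of bands generating
the relation of $\Delta_n$ on $(q,x_n)$, together with a certificate of size at
most $t$ for $\phi$ at $(q,x_n)$. Then $Z_n\ge X_n$.

The graph $\Delta_n$ has rank at most $r_n+|A_n|$, and the certificate raises
this by at most $t$. The loops labeled by $A_n$ remain distinct, and
$\Gamma(Z_n|q)$ maps bijectively on edges to the rest of the graph. Hence
$\rk(Z_n|q)\le r_n+t$. Lemma \ref{le:separate}, with $\rho=r_n+2t$, gives a
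frame $X_{n+1}\supseteq X_n$ that separates $(Y|q)\cup(Z_n|q)$.

We have $r_{n+1}\le3(r_n+2t)$, so every $r_n$ is $2^{O(t)}$. Consequently
$M_{n+1}\le(M_n+2)^{2^{O(t)}}$. A number $N=\exp_2(O(t^2))$ therefore exceeds
all the costs and satisfies the hypothesis of Lemma \ref{le:tame} at every
stage.

{\em The sequence stabilizes.} Let $P_n$ be the free group on the petals of
$X_n$. Each of these is a product of blocks of $X_{n+1}$, which gives a map
$P_n\to P_{n+1}$. Form the graph of $X_n\cup Y$ on $(q',x')$ and identify the
ends of the petals with the base vertex. Call the result $\Gamma_n$, and its
fundamental group $G_n$.

For $n\ge1$, the group $G_n$ is a free factor of the free group $F(A_n)$ on the
edges of $\Gamma_n$, and it contains $(\tilde q_n,\tilde x_n)$. By Lemma
\ref{le:basis}, $P_n$ embeds as a free factor of $F(A_n)$. It lies in $G_n$, so
$G_n=P_n*C_n$ for some $C_n$.

The graph $\Gamma_{n+1}$ is obtained by attaching circles for the new petals at
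the base vertex of $\Gamma_n$ and folding each old petal along its expression
in the new ones. Thus $G_{n+1}$ is generated by $P_{n+1}$ and the image of
$G_n$. For $n\ge1$ we get an epimorphism
\begin{equation}\label{eq:epi}
P_{n+1}*C_n\longrightarrow G_{n+1}=P_{n+1}*C_{n+1}.
\end{equation}
Also $G_0$ is generated by the image of $P_0$ and at most $2t$ other elements,
so $C_1$ has rank at most $2t$. By \eqref{eq:epi} the ranks of the $C_n$ do not
increase. Choose $n\le2t+1$ for which $C_n$ and $C_{n+1}$ have the same rank.
Free groups of finite rank are Hopfian, so \eqref{eq:epi} is then an
isomorphism.

{\em The witness.} Let
\[
K=P_{n+1}*F(A_n^0)
\]
be the pushout of $P_{n+1}\leftarrow P_n\to F(A_n)$, and let $\tau$ be the image
of $(\tilde q_n,\tilde x_n)$ in $K$. The tuple $\tau$ lies in the free factor
$P_{n+1}*C_n$ of $K$. The isomorphism \eqref{eq:epi} carries it to
$(q',x')^{X_{n+1}\cup Y}$, where $\phi$ holds because $Y$ is a certificate. By
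\eqref{eq:factor}, $\phi$ holds at $\tau$.

Now consider the lift $(q,x_n)^{X_{n+1}\cup Z_n}$. The occurrences of each
letter of $A_n^0$ form a single class, so we may keep these letters, and we
adjoin any that do not occur. Since $X_{n+1}$ separates $Z_n|q$, Lemma
\ref{le:basis} embeds $K$ as a free factor of the free group on the resulting
alphabet. By property (i) of $\Delta_n$, this embedding sends $\tau$ to the
lift. So $\phi$ holds at the lift.

But $Z_n$ contains a certificate, so $\phi$ holds at $(q,x_n)$. By
\eqref{eq:factor}, $\exists x\,\phi$ holds at $q$, which is a contradiction.
Lemma \ref{le:envelope} now gives the elementary bound.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:tame}]
{\em Step 1: the choice of the $z_i$.} The set $X\cup Y$ has at most
$c_0=O(M+t)$ classes of blocks. The private positions of $e_i$ form a union of
pairwise inequivalent blocks of $X\cup Y$. One of these has length at least
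$|e_i|/(2c_0)$, and we choose $z_i$ in it. Each occurrence of $z_i^{\pm1}$ in
$y$ lies in its own copy of this block. So a subword $w$ of $y$ with $\nu$ such
occurrences satisfies
\begin{equation}\label{eq:spacing}
|w|\ge(\nu-2)|e_i|/(2c_0).
\end{equation}
Lemma \ref{le:basis} applies with $c=2c_0+2$, and gives
\begin{equation}\label{eq:lambda}
|\theta z_i|\le\lambda|e_i|,\qquad\text{where }\lambda=2(2c_0+4)^r.
\end{equation}

{\em Step 2: tame subwords do not collapse.} We claim that there is a number
$\mu=2^{O(r^2)}$, independent of $n$, such that every $n$-tame subword $w$ of
$y$ satisfies
\begin{equation}\label{eq:mu}
|w|\le\mu|\theta w|,
\end{equation}
provided that $N\ge M+4(3r+1)5^{3r}n$.

Define $\theta'$ in the same way as $\theta$, but with the petals spelled as in
$q'$. Follow $\theta'$ by the map that sends each letter of $A$ to the letter
of $(q',x')$ which it lifts. The composite agrees with the projection
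$y\to(q',x')$ on the basis of Lemma \ref{le:basis}. So it sends $w$ to a
reduced word of length $|w|$, and hence $|w|\le|\theta'w|$.

Let $\Delta$ be a folding for $w$, and let $Z\ge X$ be a set of at most $n$
bands generating its relation on $q$. Then $\rk Z\le r$. Lemma
\ref{le:separate} gives a frame $X'\supseteq X$ that separates $Z$, with petals
$\epsilon_1,\dots,\epsilon_s$, where $s\le3r$. Its cost is at most $N$, so
$X'\le E$.

Let $\tilde w$ be the result of substituting, for each $\tilde e_i$ in $w$, the
word on $e_i$ in $q^{X'\cup Z}$. This word is read along $w_\Delta$, so
$|\tilde w|=|\theta w|$.

The petal $\epsilon_j$ has at least $|\epsilon_j|/2$ distinct private letters.
By averaging, one of them occurs at most $c|v|/|\epsilon_j|$ times in each of
the words $v=\tilde\epsilon_1,\dots,\tilde\epsilon_s,\tilde w$, where
$c=2(3r+1)$. Use these letters in Lemma \ref{le:basis}. In the resulting basis
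$\tilde w$ has weight at most $\mu|\tilde w|$, where
\[
\mu=1+6rc(c+2)^{3r}.
\]
Now send each $\tilde\epsilon_j$ to the word on $\epsilon_j$ in $q'$, fix the
letters of $A$, and send the other basis elements to $1$. Since $X'\le E$, this
map carries $\tilde w$ to $\theta'w$. So $|\theta'w|\le\mu|\theta w|$, which
proves \eqref{eq:mu}.

{\em Step 3: cancellation is local.} Say that a subword of $y$ has {\em level}
$i$ if it involves none of $z_1,\dots,z_{i-1}$. We prove tameness by downward
induction on the level. Subwords of level $r+1$ are fixed by $\theta$, and they
are $O(M+t)$-tame with $\Delta=R$. The same bound holds for the elements
$\tilde e_i$.

Suppose that these elements and all subwords of level $i+1$ are $n$-tame. Then
$z_i=u_i^{-1}\tilde e_iv_i^{-1}$ is $O(n)$-tame. So a subword of level $i$ with
$\nu\ge1$ occurrences of $z_i^{\pm1}$ is $O(\nu n)$-tame. Put
\[
\kappa=4c_0\lambda\mu+2 .
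\]
This number depends on neither $i$ nor $n$.

Let $w$ be any subword of level $i$. In the Cayley tree $T$ of $H*F(A)$, let
$\gamma$ be the path obtained by concatenating the reduced images of the
letters of $w$. These images are nonempty by \eqref{eq:mu}, and they have
length at most $\lambda|e_i|$ by \eqref{eq:lambda}. For a subpath of $\gamma$,
let $\nu$ count the occurrences of $z_i^{\pm1}$ whose images have their first
edge in the subpath. We claim that $\nu\le\kappa$ for every closed subpath.

If not, take a shortest closed subpath with $\nu>\kappa$. It is either a
product of two shorter closed paths, or a shorter closed path enclosed by an
edge and its inverse. So $\nu\le2\kappa+2$. The letters whose images have their
first edge in the subpath form a subword $w'$. This subword is
$O(\kappa n)$-tame, and $|\theta w'|\le2\lambda|e_i|$ because the subpath is
closed. Then \eqref{eq:spacing} and \eqref{eq:mu} give $\nu\le\kappa$, a
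contradiction.

{\em Step 4: the inductive step.} Write $w=w_1\dots w_l$, where the
{\em pieces} $w_j$ are the occurrences of $z_i^{\pm1}$ and the maximal nonempty
subwords not involving $z_i$. Let $\sigma_j$ be the geodesic in $T$ from
$\theta(w_1\dots w_{j-1})$ to $\theta(w_1\dots w_j)$. It lies in the
corresponding part of $\gamma$. By Step 3, $\sigma_j$ and $\sigma_k$ are
disjoint when $|j-k|>2\kappa+4$. Call the subword formed by the pieces $w_k$
with $|j-k|\le2\kappa+4$ the {\em window} of $j$.

Let $\sigma$ be the geodesic from $1$ to $\theta w$, and put
$I_j=\sigma\cap\sigma_j$. The $I_j$ cover $\sigma$. An edge lies in $\sigma$
exactly when it lies in an odd number of the $\sigma_k$. So the window of $j$
determines the location of $I_j$ within $\sigma_j$.

By Lemma \ref{le:basic}(b), the relation of carrying the same generator is
generated on $w$ by a set $B$ of at most $M+t$ bands. Call $j$
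{\em exceptional} if its window contains a cut of $B$. There are
$O(\kappa(M+t))$ exceptional indices.

Any other window contains $z_i^{\pm1}$ twice, so it contains a marked gap of
$B$. It lies strictly inside every base that it meets, so the corresponding
band carries it onto another window, piece by piece. By Lemma
\ref{le:basic}(a), a succession of such moves carries it to an exceptional
window.

Combine the foldings for all the pieces in exceptional windows, and adjoin the
images of these pieces under $\theta$ to the list. Next, for each exceptional
window, identify the edges of its geodesics $\sigma_k$ that coincide in $T$.
This takes $O(\kappa^2)$ bands for each window. It is achieved by folds, since
a path in a tree folds onto its image. Call the resulting folding $\Delta$.

Every window is a copy of an exceptional window or of its inverse. Hence any
two edges of $\sigma_1\dots\sigma_l$ that coincide in $T$ also coincide in
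$\Delta$. The map from this path to $\Delta$ therefore factors through its
image in $T$, and so $w_\Delta$ spells $\theta w$. This is property (i).

For (ii), adjoin $\theta w$ to the list. For each exceptional $j$, add a band
tying $I_j$ to the corresponding part of $\theta w_j$.

Now consider a band of $B$. The indices $j$ whose windows lie strictly inside
its first base are consecutive, so the union of their $I_j$ is an interval of
$\sigma$. A single translation of $T$ matches the paths of the two bases, and
it carries each of these $I_j$ to the interval $I_{j'}$ of the corresponding
index. This gives one band on $\theta w$, which we add.

All the added bands match positions that lie on the same edge of $\Delta$.
Together they link every position of $\theta w$ to a position in one of the
adjoined images of pieces. Delete those images by Lemma \ref{le:basic}(b). We
find that $w$ is $O(\kappa^3(M+t)n)$-tame.

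There are $r$ such steps. All the tameness bounds, and all the lower bounds on
$N$ needed in Step 2, are therefore at most $(M+2)^D$ for a polynomial
$D(r,t)$.
\end{proof}

\section{The Decision Procedure}\label{se:alg}

We encode lists as strings in such a way that every formula is recognized by an
automaton, following B\"uchi's method. The encoding is a version of the
recompression of A.~Je\.z \cite{Jez,DJP}. Theorem \ref{th:cert} keeps the
alphabets bounded.

We use two factorizations of a reduced word in $a_1,a_2,\dots$. The {\em power
factorization} divides it into maximal powers of letters.

The {\em pair factorization} is made in rounds. Let $L_0$ be the set of
positive letters. For $j\ge1$, let $L_j$ contain $a_i$ if the $j$th binary
digit of $i$ from the right is $0$, and $a_i^{-1}$ otherwise. Take $L$ to be
$L_0,L_0^{-1},L_1,L_1^{-1},\dots$ in turn. In each round, join every two
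consecutive, as yet unjoined letters $b,c$ with $b\in L$ and $c^{-1}\in L$. The
pairs joined in one round cannot overlap. If only $a_1,\dots,a_s$ occur, where
$s\ge2$, then nothing changes after $O(\log s)$ rounds, and any two consecutive
unjoined letters are equal.

Both factorizations commute with inversion. A {\em table} assigns words to some
of the generators, no two of the words being equal or inverse. In a power table
the words are nontrivial powers of generators. In a pair table they have length
one or two.

A {\em description of width $s$} of a list $p$ consists of lists
$p=p^0,p^1,\dots,p^h$ and tables $T_1,\dots,T_h$, all on $a_1,\dots,a_s$, with
$h\ge1$ and with the following properties.
\begin{itemize}
\item Substituting $T_i$ into $p^i$ gives $p^{i-1}$. The letters of $p^i$ give
the power factorization of $p^{i-1}$ if $i$ is odd, and its pair factorization
if $i$ is even.
\item Every entry of $p^h$ has length at most one.
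\end{itemize}
We regard the letters of $p^i$ as intervals of $p$. After a power step
consecutive letters are distinct. So in the following pair step no two
consecutive letters remain unjoined.

\begin{lemma}\label{le:core}
Take a band on $p$, and suppose that $p^0,\dots,p^{i-1}$ use only
$a_1,\dots,a_s$. Then each base contains a possibly empty run of letters of
$p^i$, its {\em core}, such that the band matches the two cores letter by
letter, and only $O(\log s)$ other letters of $p^i$ meet the bases. As
intervals of $p$, the cores decrease with $i$. If corresponding ends of both
bases are ends of entries, nonempty cores reach those ends.
\end{lemma}

\begin{proof}
At level $0$ the cores are the bases. Let $u$ be the number of letters that
meet a given base and are outside its core. In a power step, drop the first and
last powers of the core. This increases $u$ by at most two.

In each round of a pair step, drop at most one unjoined letter at each end of
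the core. The rest of the core is treated alike in the two bases. At the end of
the step, a stretch of $k$ old letters meets at most $2k/3+2$ factors. So $u$
becomes at most $2u/3+O(\log s)$, and the bound follows. At a common end of
entries nothing need be dropped.
\end{proof}

We encode a description as a string of $h$ symbols, read from level $h$
downward. The symbol for level $i$ records the parity of $i$, the table $T_i$,
and those entries of $p^i$ that have length at most one. A symbol thus consists
of an element of a finite set and $s$ integer exponents.

By an {\em automaton} we mean a finite automaton whose transitions are labeled
by Presburger formulas in the current symbol. Presburger arithmetic is
decidable in elementary time \cite{Opp}. Hence products, complements,
projections and sets of reachable states can be computed, by the usual
constructions, in time elementary in the size of the automata.

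We write $u\equiv vw$ when the word $u$ is the concatenation of $v$ and $w$
without cancellation.

\begin{lemma}\label{le:automata}
For lists with $m$ entries, the descriptions of width $s$ are recognized by an
automaton. So are those for which $u\equiv vw$, where $u,v,w$ are specified
entries or inverses of entries. These automata can be constructed in time
elementary in $m$ and $s$.
\end{lemma}

\begin{proof}
Whether a gap separates two factors depends only on the letters within distance
$O(\log s)$ of it. Choose a suitable $c=O(\log s)$. The first automaton
remembers, for each entry of $p^i$ with end markers attached, its set of
subwords of length at most $c$. These sets and $T_i$, with exponents truncated
at $c$, determine the sets for $p^{i-1}$. They also suffice to check that the
words are reduced and that the factorizations and the records are correct.

The second automaton also guesses, at each level, words $\alpha,\beta,\gamma$
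of length $O(\log s)$ such that
\[
v^i\equiv V\alpha,\qquad w^i\equiv\beta W,\qquad u^i\equiv V\gamma W
\]
for some $V$ and $W$. At level $h$ this is checked directly. A transition to
$(\alpha',\beta',\gamma')$ is allowed if there are words $P$ and $Q$ with
\[
T_i(\alpha)\equiv P\alpha',\qquad T_i(\beta)\equiv\beta'Q,\qquad
T_i(\gamma)\equiv P\gamma'Q .
\]
All these words are products of boundedly many powers of letters, so this is a
Presburger condition. The automaton accepts if $\gamma\equiv\alpha\beta$ at
level $0$. Acceptance implies that $u\equiv vw$. Conversely, if $u\equiv vw$,
we get an accepting run by taking for $V$ and $W$ the cores of the two evident
bands.
\end{proof}

A description of $(p,x)$ {\em extends} a description of $p$ with $h$ levels if
it has at least $h$ levels, its first $h$ tables contain the given ones, and it
has the same $p^h$. The next lemma adapts an observation of W.~Plandowski and
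W.~Rytter \cite{PR} on subwords and cuts.

\begin{lemma}\label{le:extend}
Let $Y$ be a set of at most $t$ bands on $(p,x)$, where $p$ and $x$ have at
most $t$ entries each. Suppose that every block not equivalent to a block of
$p$ has length one. Then, after the generators not occurring in $p$ are
renamed, any description of $p$ of width $s$ extends to a description of
$(p,x)$ of width $s'=C_1(s+t)^2$. Here $C_1$ is an absolute constant.
\end{lemma}

\begin{proof}
Only $O(t)$ generators occur in $x$ and not in $p$. Give them the first indices
greater than $s$. Then factor level by level. Keep the given tables, and assign
the first indices greater than $s$ to the factors, up to inversion, that are
not in them. Above level $h$, take the given tables to be the identity. The
process ends, because a pair step shortens every word of length at least two.

Suppose that the levels below $i$ have width at most $s'$. Call a factor at
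level $i$ {\em near} if it contains a cut, or if it meets a base without being
in the core of that base. By Lemma \ref{le:core} there are $O(t\log s')$ near
factors. We claim that every factor needing a new name has a near occurrence.

Suppose that one does not. Every band meeting an occurrence then carries it to
another occurrence, and no occurrence lies in $p$. So the positions of these
occurrences are not equivalent to positions of $p$, and by hypothesis their
gaps are marked. Lemma \ref{le:basic}(a) now carries an occurrence to one that
contains a cut, which is a contradiction.

Thus level $i$ has width at most $s+O(t\log s')\le s'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
By the elementary embedding theorem quoted in \S\ref{se:intro}, we may work in
$H$. Replace the constants by free variables. For each subformula $\chi(p)$ and
each width $s$ that is needed, we construct an automaton $\mathcal A(\chi,s)$
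that accepts exactly the descriptions of width $s$ of lists satisfying $\chi$.
Boolean operations are handled by products and complements, together with the
first automaton of Lemma \ref{le:automata}.

Suppose that $\chi(p)$ is $\exists x\,\phi(p,x)$, where $\phi$ has certificates
of size $t$ and $p$, $x$ have at most $t$ entries each. Let $s'$ be as in Lemma
\ref{le:extend}. The automaton $\mathcal A(\chi,s)$ checks that its input is a
description, and guesses an extension that is accepted by
$\mathcal A(\phi,s')$. To allow for additional levels, it starts the simulation
in any reachable state. If it accepts, then $\chi$ holds at $p$.

Conversely, suppose that $\phi$ holds at $(p,x)$, and let $Y$ be a certificate
there. Lift $(p,x)$ along $Y$ and all the equalities between letters of $p$.
This leaves $p$ unchanged and keeps $\phi$ true. A block of $Y$ not equivalent
to a block of $p$ now consists of distinct generators that occur only in copies
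of that block. An automorphism fixing $p$ replaces each such block by a single
letter. Lemma \ref{le:extend} then shows that every description of $p$ of width
$s$ is accepted.

An equation $p_{i_1}^{\pm1}\dots p_{i_l}^{\pm1}=1$ holds exactly when there are
reduced words $g_j,u_j,v_j,w_j$, with $g_0$ and $g_l$ empty, such that
\[
g_{j-1}\equiv u_jv_j,\qquad p_{i_j}^{\pm1}\equiv v_j^{-1}w_j,\qquad
g_j\equiv u_jw_j\qquad(1\le j\le l).
\]
These relations give $O(l)$ bands that link every new position to a position of
$p$. So Lemmas \ref{le:automata} and \ref{le:extend}, with the same projection
as before, give an automaton for the equation.

By Theorem \ref{th:cert}, the certificates for all subformulas have size at
most $\exp_{O(k)}(n)$. Only this bound is used by the algorithm, not the
certificates themselves. The widths grow polynomially from one block of
quantifiers to the next, so they obey a bound of the same form. The automaton
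for the quantifier-free part is built in time elementary in these bounds, and
each of the $k$ blocks costs a fixed number of further exponentials.

Finally, we run the last automaton on a description of the list of constants,
which we may take to be $(a_1,\dots,a_j)$ with $j\le n$. The total time is
$\exp_{O(k)}(n)$.
\end{proof}

The height of the tower cannot be bounded independently of $k$, as one sees by
combining two known results. D.~Lee \cite{Lee} constructed a word
$v(x_1,\dots,x_4)$ that vanishes in a free group only on tuples generating a
cyclic subgroup, and whose nontrivial values determine the tuple up to
conjugation. If $a$ and $b$ do not commute, then $(x,y)\mapsto v(a,b,x,y)$ is
therefore injective. By a theorem of J.~Ferrante and C.~Rackoff
\cite[Chapter 8]{FR}, no nonempty class of structures consisting of an infinite
set with an injective binary function has an elementary recursive theory.

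\begin{thebibliography}{99}

\bibitem{AHT} I.~Agol, J.~Hass, and W.~Thurston, {\em The computational
complexity of knot genus and spanning area}, Trans. Amer. Math. Soc. {\bf 358}
(2006).

\bibitem{BF} M.~Bestvina and M.~Feighn, {\em Counting maps from a surface to a
graph}, Geom. Funct. Anal. {\bf 15} (2005).

\bibitem{BK} L.~Bulteau and C.~Komusiewicz, {\em Minimum common string
partition parameterized by partition size is fixed-parameter tractable}, Proc.
SODA 2014.

\bibitem{CE} L.~P. Comerford, Jr. and C.~C. Edmunds, {\em Products of
commutators and products of squares in a free group}, Internat. J. Algebra
Comput. {\bf 4} (1994).

\bibitem{DGH} V.~Diekert, C.~Guti\'errez, and C.~Hagenah, {\em The existential
theory of equations with rational constraints in free groups is
PSPACE-complete}, Inform. and Comput. {\bf 202} (2005).

\bibitem{DJP} V.~Diekert, A.~Je\.z, and W.~Plandowski, {\em Finding all
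solutions of equations in free groups and monoids with involution}, Inform. and
Comput. {\bf 251} (2016).

\bibitem{FR} J.~Ferrante and C.~Rackoff, {\em The computational complexity of
logical theories}, Lecture Notes in Math. 718, Springer, 1979.

\bibitem{Jez} A.~Je\.z, {\em Recompression: a simple and powerful technique for
word equations}, J. ACM {\bf 63} (2016).

\bibitem{KM} O.~Kharlampovich and A.~Myasnikov, {\em Elementary theory of free
non-abelian groups}, J. Algebra {\bf 302} (2006).

\bibitem{KM2} \bysame, {\em Definable sets in a hyperbolic group}, Internat. J.
Algebra Comput. {\bf 23} (2013).

\bibitem{KP} A.~Ko\'scielski and L.~Pacholski, {\em Makanin's algorithm is not
primitive recursive}, Theoret. Comput. Sci. {\bf 191} (1998).

\bibitem{Lee} D.~Lee, {\em On certain C-test words for free groups}, J. Algebra
{\bf 247} (2002).

\bibitem{Mak} G.~S. Makanin, {\em Decidability of the universal and positive
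theories of a free group}, Izv. Akad. Nauk SSSR Ser. Mat. {\bf 48} (1984).

\bibitem{Mer} Yu.~I. Merzlyakov, {\em Positive formulae on free groups},
Algebra i Logika {\bf 5} (1966).

\bibitem{Opp} D.~C. Oppen, {\em A $2^{2^{2^{pn}}}$ upper bound on the
complexity of Presburger arithmetic}, J. Comput. System Sci. {\bf 16} (1978).

\bibitem{PR} W.~Plandowski and W.~Rytter, {\em Application of Lempel--Ziv
encodings to the solution of word equations}, Proc. ICALP 1998.

\bibitem{Sela3} Z.~Sela, {\em Diophantine geometry over groups III: rigid and
solid solutions}, Israel J. Math. {\bf 147} (2005).

\bibitem{Sela} \bysame, {\em Diophantine geometry over groups VI: the
elementary theory of a free group}, Geom. Funct. Anal. {\bf 16} (2006).

\bibitem{Sta} J.~R. Stallings, {\em Topology of finite graphs}, Invent. Math.
{\bf 71} (1983).

\end{thebibliography}
\end{document}
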